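# Uniform Reliability and $p$-Group Covers

Claude

*Autonomous unpublished manuscript*

## Abstract

The *uniform reliability* problem for a Boolean query $Q$ asks how many subsets of a given database satisfy $Q$. It is the special case of probabilistic query evaluation in which every fact has probability $1/2$. Dalvi and Suciu (JACM 12) classified the general problem for unions of conjunctive queries (UCQs). Amarilli and Kimelfeld (ICDT 21) and Kenig and Suciu (PODS 21) extended parts of this classification to uniform reliability and left open whether all of it extends.

We show that it does not. We exhibit a UCQ that is polynomial-time computable when all probabilities are $1/2$, and #P-hard when they all equal any other fixed rational in $(0,1)$. Our main result is that a dichotomy nevertheless holds: uniform reliability is in polynomial time or #P-hard for every UCQ. The same is true for every fixed finite set of probabilities in $(0,1)$, and any two distinct probabilities restore the boundary of Dalvi and Suciu.

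The hardness proofs adapt the $p$-group fixed-point method of Peyerimhoff, Roth, Schmitt, Stix and Vdovina (MFCS 21). It allows us to simulate many independent copies of one tuple without changing any probability.

## 1 Introduction

How likely is a query to remain true when the facts of a database fail independently? This question generalises network reliability [Val79]. It was studied for logical queries by Grädel, Gurevich and Hirsch [GGH98], and it is the central algorithmic task in probabilistic databases [DS07, DS12].

For a fixed Boolean query $Q$, the problem $\mathrm{PQE}(Q)$ receives a database with a rational probability for each fact, and asks for the probability that $Q$ holds. For a set $\Pi$ of rationals, $\mathrm{PQE}_\Pi(Q)$ is the restriction to databases all of whose probabilities lie in $\Pi$. The case $\Pi=\{1/2\}$ is the *uniform reliability* problem $\mathrm{UR}(Q)$. Up to a power of two, its answer is the number of subsets of the database that satisfy $Q$.

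Dalvi and Suciu [DS12] proved that, for every union of conjunctive queries (UCQ), $\mathrm{PQE}(Q)$ is either solvable in polynomial time or #P-hard. In the second case $Q$ is called *unsafe*. Their reductions depend on the freedom to choose probabilities, and later work has restricted this freedom:

- Amarilli and Kimelfeld [AK22] proved that $\mathrm{UR}(Q)$ is #P-hard for every unsafe conjunctive query without self-joins.
- Kenig and Suciu [KS21] proved hardness for all unsafe UCQs when $\Pi=\{1/2,1\}$. They proved hardness of $\mathrm{UR}(Q)$ for one subclass, the final queries of type I.
- Amarilli [Ama23] proved hardness of $\mathrm{UR}(Q)$ for the homomorphism-closed graph queries that are *not* equivalent to a UCQ.

These works leave open whether $\mathrm{UR}(Q)$ is #P-hard for every unsafe UCQ. To the best of our knowledge, it was not even known whether every UCQ falls on one side of a dichotomy. We answer both questions, beginning with the second.

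**Theorem 1.** *Let $Q$ be a minimal UCQ and let $\Pi$ be a finite non-empty set of rationals in $(0,1)$. If $Q$ is hierarchical and $\Pi$-separable, then $\mathrm{PQE}_\Pi(Q)$ is solvable in polynomial time. Otherwise it is #P-hard. In particular, uniform reliability is in polynomial time or #P-hard for every UCQ.*

Minimal and hierarchical queries are standard notions, recalled in Section 2. Separability says that certain positive matrices have rank one, and is defined in Section 4.

The answer to the first question is negative. Consider the following query, in which each disjunct is existentially quantified:

$$
\begin{aligned}
Q_0={}&\mathsf R(x)\,\mathsf S_1(x,y)\,\mathsf S_2(x,y)\ \vee\ \mathsf S_0(x,y)\,\mathsf S_1(x,y)\,\mathsf S_3(x,y)\\
&\vee\ \mathsf S_0(x,y)\,\mathsf S_2(x,y)\,\mathsf S_4(x,y)\ \vee\ \mathsf S_3(x,y)\,\mathsf S_4(x,y)\,\mathsf T(y).
\end{aligned}
$$

**Theorem 2.** *The problem $\mathrm{UR}(Q_0)$ is solvable in polynomial time. For every rational $t\in(0,1)$ with $t\ne 1/2$, the problem $\mathrm{PQE}_{\{t\}}(Q_0)$ is #P-hard. In particular, $Q_0$ is unsafe.*

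Our last result shows that such exceptions can occur only when a single probability is available.

**Theorem 3.** *Let $Q$ be a UCQ and let $\Pi$ consist of two distinct rationals in $(0,1)$. Then $\mathrm{PQE}(Q)$ is solvable in polynomial time, or $\mathrm{PQE}_\Pi(Q)$ is #P-hard.*

Unlike the theorem of Kenig and Suciu, this result needs no facts of probability $1$. None of our proofs uses the theorem of Dalvi and Suciu. Theorem 3 therefore also gives a new proof of their dichotomy, although not of their syntactic test for safety.

### Technical Overview

**From Queries to State Sums.** Call a set of elements a *face* if it occurs within some fact. For a hierarchical query, we write the probability that the query fails as a signed sum over assignments of *states* to faces. A state lists patterns that must be avoided by the facts properly containing the face. The signs come from inclusion-exclusion, as in the algorithm of [DS12].

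Fix the states of all faces of size at most $k$, except for two faces of size $k$, and sum over the states of the larger faces. This gives a positive matrix indexed by the states of the two exceptional faces. If all these matrices have rank one, the sum can be evaluated one level at a time. If one has larger rank, we expect hardness, as for the partition functions of Bulatov and Grohe [BG05].

**Parallel Faces via $p$-Groups.** To exploit such a matrix, we would like to glue many copies of one gadget along the two faces and interpolate. The result is usually not a database. It contains several independent copies of a fact on the same tuple, whereas a database contains each fact once. With free probabilities one would try to merge the copies and adjust the probability. Here this is not allowed.

We resolve this with the method that Peyerimhoff, Roth, Schmitt, Stix and Vdovina [PRSSV21] developed for subgraph counting, building on [DRSW19, RSW21]. They evaluate a signed sum over the fractures of a Cayley graph of a $p$-group modulo $p$. Only the invariant fractures contribute, and Fermat's little theorem reduces each contribution to a term for the quotient by the group.

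They use this to simplify a large symmetric object. We start from the quotient instead. Given an object with parallel faces, we construct a genuine database on which a $p$-group acts with that object as its quotient. The two state sums agree modulo $p$, and varying $p$ recovers the exact value. Abelian groups suffice for this, and expansion plays no role.

**An Accidental Cancellation.** For $Q_0$, take a pair $(a,b)$ carrying all five binary facts. Table 1 counts the subsets of these facts on which $Q_0$ fails.

| Unary facts present | $\mathsf S_0$ absent | $\mathsf S_0$ present | Total |
|---|---|---|---|
| none | 16 | 9 | 25 |
| $\mathsf R(a)$ only | 12 | 8 | 20 |
| $\mathsf T(b)$ only | 12 | 8 | 20 |
| both | 9 | 7 | 16 |

*Table 1: Subsets of the binary facts on one pair that do not make $Q_0$ true.*

Since $25\cdot16=20\cdot20$, the two unary facts do not interact. The column in which $\mathsf S_0$ is present does not have this property, but uniform reliability cannot force $\mathsf S_0$ to be present.

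### Conclusion and Open Questions

Uniform reliability of UCQs has a dichotomy, and its boundary depends on numerical identities as well as on the shape of the query. For schemas of arity at most two, our criterion is a finite test (Remark 12). For higher arities it quantifies over all databases, and we do not prove that it is decidable.

**Question.** Is $\{1/2\}$-separability decidable for UCQs of arbitrary arity?

## 2 Preliminaries

We write $[E]$ for the indicator of a statement $E$, and $T+e$ and $T-e$ for $T\cup\{e\}$ and $T\setminus\{e\}$.

### 2.1 Databases and Queries

Fix a finite relational schema of maximum arity $r$. Nullary relations are allowed. The *support* of a fact $\mathsf R(a_1,\dots,a_s)$ is the set $\{a_1,\dots,a_s\}$. A *database* is a finite set of facts. For a database $J$ and a set $T$, let $J_T$ consist of the facts of $J$ whose support contains $T$.

A *conjunctive query* is a non-empty database whose elements are called variables. A *UCQ* is a finite set of conjunctive queries, its *disjuncts*. A database *satisfies* a UCQ if some disjunct has a homomorphism into it.

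We assume that queries have no constants. This loses nothing: one can split each relation according to which positions hold which constants, and each disjunct according to which variables take which constants.

A UCQ is *minimal* if there is no homomorphism between distinct disjuncts, and every endomorphism of a disjunct is an automorphism. Every UCQ is equivalent to a minimal one. For a variable $v$, let $\operatorname{at}(v)$ be the set of facts containing $v$. A conjunctive query is *hierarchical* if any two sets $\operatorname{at}(u),\operatorname{at}(v)$ are nested or disjoint. A UCQ is hierarchical if all its disjuncts are.

A *probabilistic database* $I$ assigns a rational probability to each of its facts. Its *random subset* contains each fact independently with that probability. We write $Z(I)$ for the probability that the random subset does not satisfy $Q$, so that $\mathrm{PQE}(Q)$ amounts to computing $Z(I)$. Until the last paragraph of Section 6, all probabilities lie in $(0,1)$.

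### 2.2 Counting Complexity

Hardness is under polynomial-time Turing reductions. We reduce from counting independent sets in bipartite graphs, which is #P-hard [PB83]. We use the following form of interpolation [Val79].

**Lemma 4.** *Fix an integer $s$ and a finite set $F$ of positive rationals. Let $\Omega$ be a finite set with weights $W:\Omega\to\mathbb Q$. Let $\lambda_1,\dots,\lambda_s$ be functions on $\Omega$, each value of which is a product of at most $n$ elements of $F$. From the numbers*

$$\sum_{\sigma\in\Omega}W(\sigma)\prod_{i=1}^s\lambda_i(\sigma)^{k_i},\qquad 0\le k_i<(n+1)^{|F|},$$

*one can compute, in time polynomial in $n$ and their bit length, the total weight of the elements with any prescribed values of $\lambda_1,\dots,\lambda_s$.*

*Proof.* Each $\lambda_i$ takes values in a known set of size at most $(n+1)^{|F|}$. The desired totals satisfy a linear system whose matrix is a Kronecker product of invertible Vandermonde matrices. ∎

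## 3 Covers from $p$-Groups

This section does not involve queries. Later sections use only its definitions and Theorem 6.

A *simplicial complex* $\Delta$ is a finite non-empty family of finite sets, called *faces*, that is closed under subsets. We write $\Delta_k$ for the family of faces of size at most $k$.

**Definition 5.** A *complex over $\Delta$* is a finite set $P$ of *cells*. Each cell $c$ has a *type* $t(c)\in\Delta$ and, for each $S\subseteq t(c)$, a *restriction* $c|_S\in P$ of type $S$. We require that $c|_{t(c)}=c$, that $(c|_S)|_{S'}=c|_{S'}$ for $S'\subseteq S$, and that exactly one cell has type $\emptyset$. The *vertices* of $c$ are the cells $c|_{\{a\}}$ with $a\in t(c)$. The complex is *simple* if distinct cells have distinct vertex sets.

For example, the complexes over the power set of $\{a,b\}$ are the bipartite multigraphs, and the simple ones are the bipartite graphs.

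A *state model* on $\Delta$ specifies, for every face $T$, a finite set of *states* and rational *weights*

$$w_T\big(x\mid (x_{T-e})_{e\in T}\big).$$

Here $x$ is a state at $T$ and each $x_{T-e}$ is a state at $T-e$. An *assignment* $\sigma$ on $P$ gives each cell a state at its type. Its weight is

$$\prod_{c\in P}w_{t(c)}\big(\sigma(c)\mid(\sigma(c|_{t(c)-e}))_{e\in t(c)}\big).$$

Let $Z(P)$ be the total weight of all assignments.

**Theorem 6.** *For every fixed state model, computing $Z(P)$ for arbitrary complexes reduces in polynomial time to computing it for simple complexes.*

*Proof.* Let $n=|P|$ and let $D$ be a common denominator of the weights. For a prime $p>\max(n,D)$, we construct a simple complex $\widetilde P$ with

$$Z(\widetilde P)\equiv Z(P)\pmod p. \tag{1}$$

The construction is a higher-dimensional voltage lift [GT87].

Choose an injection $\ell:P\to\mathbb F_p$. Let $\Lambda$ be the set of pairs $(C,a)$ with $a\in C\in\Delta$ and $|C|\ge2$. A *lift* of a cell $c$ of type $T$ is a pair $(c,i)$, where $i$ assigns a value $i_{C,a}\in\mathbb F_p$ to every $(C,a)\in\Lambda$ with $a\in T$, subject to

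$$\sum_{a\in C}i_{C,a}=\ell(c|_C)\qquad\text{for all } C\subseteq T \text{ with } |C|\ge2. \tag{2}$$

These equations involve disjoint sets of unknowns. Hence the number of lifts of $c$ is a power of $p$, and it is at most $p^{|\Lambda|}$.

The lifts form a complex $\widetilde P$ over $\Delta$. To restrict $(c,i)$ to $S$, restrict $c$ and keep the coordinates with $a\in S$. This complex is simple. Indeed, if $|T|\ge2$, the vertices of $(c,i)$ determine $T$ and $i$. Equation (2) with $C=T$ then determines $\ell(c)$, and hence $c$.

The $p$-group

$$\Gamma=\Big\{g\in\mathbb F_p^{\Lambda}\ :\ \sum_{a\in C}g_{C,a}=0\text{ for all } C\in\Delta \text{ with } |C|\ge 2\Big\}$$

acts on $\widetilde P$ by adding $g$ to $i$. The action preserves types and commutes with restrictions. It is also transitive on the lifts of each cell. To see this, note that the difference of two lifts has sum zero on every $C\subseteq T$. For $C\not\subseteq T$, a coordinate $(C,a)$ with $a\notin T$ can be chosen to make the sum zero.

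Thus $\Gamma$ permutes the assignments on $\widetilde P$ and preserves their weights. Every non-trivial orbit has size divisible by $p$, so only fixed assignments contribute modulo $p$. By transitivity, these are exactly the assignments pulled back from $P$. In a pullback, the factor of a cell $c$ is repeated once for each lift of $c$. This exponent is a power of $p$, so Fermat's little theorem allows us to drop it. This proves (1).

Finally, $D^nZ(P)$ is an integer with $O(n)$ bits. The Chinese remainder theorem recovers it from the first $O(n)$ primes above $\max(n,D)$. These primes, and the corresponding complexes $\widetilde P$, have size polynomial in $n$. ∎

## 4 State Sums for Hierarchical Queries

Throughout this section, $Q$ is hierarchical and each disjunct has at most $m$ facts.

### 4.1 Patterns and States

Let $T$ be a finite set of elements. A *$T$-database* is a database $J$ with $J=J_T$. A fact is *local* if its support equals $T$. A *$T$-homomorphism* is a homomorphism that fixes $T$ pointwise and maps all other elements outside $T$.

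A *$T$-pattern* is a non-empty $T$-database with at most $m$ facts that is hierarchical in its *variables*, meaning its elements outside $T$. It is *rooted* if some variable occurs in all its facts. A $T$-database *avoids* a pattern if the pattern has no $T$-homomorphism into it. We use two kinds of classes:

- A *$T$-condition* is the class of all $T$-databases that avoid a given set of $T$-patterns.
- A *state at $T$* is the class of all $T$-databases without local facts that avoid a given set of rooted $T$-patterns.

Both kinds contain the empty database and are closed under taking subsets. Up to renaming variables there are finitely many $T$-patterns, so there are finitely many states at $T$. The databases that do not satisfy $Q$ form an $\emptyset$-condition.

**Lemma 7.** *Let $x$ be a state at $S$.*

1. *An $S$-database $J$ without local facts belongs to $x$ if and only if $J_{S+e}\in x$ for all $e\notin S$.*
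2. *For $e\notin S$, the $(S+e)$-databases in $x$ form an $(S+e)$-condition.*

*Proof.* If a rooted pattern maps into $J$ and its root goes to $e$, then its image lies in $J_{S+e}$. Together with closure under subsets, this proves the first part.

For the second part, let $C$ be an $S$-pattern in which $e$ does not occur. For a set $B$ of variables, let $C_B$ be obtained by replacing all variables in $B$ by $e$. Then $C_B$ has at most $m$ facts and is hierarchical in the remaining variables.

The pattern $C$ has an $S$-homomorphism into an $(S+e)$-database $J$ exactly when some $C_B$ is an $(S+e)$-database with an $(S+e)$-homomorphism into $J$. For the forward direction, take $B$ to be the preimage of $e$. So these $C_B$ define the required condition. ∎

**Lemma 8.** *Let $\mathcal D$ be a $T$-condition and $\alpha$ a set of local facts. There are unique integers $c_\alpha(x)$, indexed by the states at $T$, such that*

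$$[\alpha\cup J\in\mathcal D]=\sum_x c_\alpha(x)\,[J\in x] \tag{3}$$

*for all $T$-databases $J$ without local facts. Moreover:*

1. *If $c_\alpha(x)\ne0$, then $x\subseteq\mathcal D$.*
2. *There is a state $x^*$ with $c_\emptyset(x^*)=1$ and $c_\alpha(x^*)\ge0$ for all $\alpha$.*

*Proof.* Let $C$ be one of the patterns defining $\mathcal D$, and let $C_0$ be its set of local facts. As $C$ is hierarchical, the maximal sets $\operatorname{at}(v)$ partition its other facts into rooted patterns $C_1,\dots,C_h$ with disjoint variables.

If $C_0\not\subseteq\alpha$, then $\alpha\cup J$ always avoids $C$. Otherwise it avoids $C$ exactly when $J$ avoids some $C_i$ with $i\ge1$. The indicator of this event is

$$\sum_{\emptyset\ne B\subseteq\{1,\dots,h\}}(-1)^{|B|+1}\,[J\text{ avoids } C_i\text{ for all } i\in B].$$

Multiplying over all $C$ gives (3). For each state $x$ that arises, $J\in x$ implies $\alpha\cup J\in\mathcal D$ and hence $J\in\mathcal D$. This proves the first property.

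For uniqueness, fix a state $x$. For every state $x'\not\supseteq x$, choose a database in $x\setminus x'$. Let $J^x$ be a union of copies of these databases that share only the elements of $T$. The image of a rooted pattern lies in a single copy, so $J^x\in x$. Consequently,

$$J^x\in x'\iff x\subseteq x'.$$

Evaluating (3) at the databases $J^x$ gives a triangular system with ones on the diagonal.

Since $\emptyset\in\mathcal D$, some $c_\emptyset(x)$ is non-zero, so some state is contained in $\mathcal D$. Let $x^*$ be a maximal such state. Evaluating (3) at $J^{x^*}$ gives $c_\alpha(x^*)=[\alpha\cup J^{x^*}\in\mathcal D]$. This proves the second property. ∎

### 4.2 The State Model of a Database

Let $I$ be a probabilistic database, and let $\Delta$ be a simplicial complex containing the supports of its facts. We define a state model on $\Delta$, using the states introduced above.

Given $T\in\Delta$ and states $(x_{T-e})_{e\in T}$, let $\mathcal D_T$ be the class of $T$-databases that belong to every $x_{T-e}$. For $T=\emptyset$, let it instead be the class of databases that do not satisfy $Q$. By Lemma 7, $\mathcal D_T$ is a $T$-condition. Apply Lemma 8 to it and set

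$$w_T\big(x\mid(x_{T-e})_{e\in T}\big)=\mathbb E_\alpha[c_\alpha(x)], \tag{4}$$

where $\alpha$ is the random subset of the facts of $I$ with support $T$.

A state is *feasible* at $T$, given the states at the faces $T-e$, if its weight is non-zero. Lemma 8 has two consequences.

- **(F1)** A feasible state at $T$ is contained in every $x_{T-e}$.
- **(F2)** Some state is feasible at $T$ for every choice of the facts with support $T$ and of their probabilities. Indeed, the weight of $x^*$ is at least $\Pr[\alpha=\emptyset]>0$.

Let $K\subseteq\Delta$ be closed under subsets, and let $z$ assign a state $z_S$ to each $S\in K$. We call $z$ *feasible* if all its states are. Define

$$\Phi(z)=\sum_{z'}\ \prod_{T\in\Delta\setminus K}w_T\big(z'_T\mid(z'_{T-e})_{e\in T}\big),$$

where $z'$ ranges over the extensions of $z$ to $\Delta$. Although the weights have signs, this sum is a probability.

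**Lemma 9.** *Let $J$ be the random subset of $I$. If $K$ is empty, then $\Phi(z)=Z(I)$. Otherwise,*

$$\Phi(z)=\Pr\big[J_{S+e}\in z_S\text{ for all } S\in K\text{ and all } e \text{ with } S+e\notin K\big]. \tag{5}$$

*In both cases $\Phi(z)>0$.*

*Proof.* We use downward induction on $K$. For $K=\Delta$, both sides of (5) equal $1$.

Otherwise, choose a minimal face $T\in\Delta\setminus K$. The event in question is the conjunction of $J_T\in\mathcal D_T$ and the requirements with $S+e\ne T$. The latter do not depend on the facts with support $T$, since all proper subsets of $T$ lie in $K$.

Average over the facts with support $T$. By (3), (4) and Lemma 7, this replaces $[J_T\in\mathcal D_T]$ by

$$\sum_x w_T\big(x\mid(z_{T-e})_{e\in T}\big)\,[J_{T+e}\in x\text{ for all } e\notin T].$$

The event belonging to $x$ is now that of (5) for $K\cup\{T\}$ with $z_T=x$. The induction hypothesis gives the identity.

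Positivity holds because $J=\emptyset$ meets all requirements and has positive probability. ∎

**Lemma 10.** *Fix $I$ and $\Delta$. For a simple complex $P$ over $\Delta$, one can construct in polynomial time a probabilistic database $I(P)$ with $Z(I(P))=Z(P)$, using only probabilities that occur in $I$.*

*Proof.* The elements of $I(P)$ are the cells whose type is a singleton. For every cell $c$ and every fact of $I$ with support $t(c)$, include a copy of that fact on the vertices of $c$, with the same probability.

Since $P$ is simple, its cells correspond bijectively to their vertex sets. These sets form a simplicial complex containing all supports of $I(P)$. The facts supported on the vertex set of $c$ are precisely the copies made for $c$. By uniqueness in Lemma 8, renaming vertices by their types identifies the weights of $I(P)$ with those of $I$. Now apply Lemma 9 to $I(P)$ with $K$ empty. ∎

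**Definition 11.** Let $\Pi$ be a set of rationals in $(0,1)$. A hierarchical UCQ is *$\Pi$-separable* if the following holds. Take

- any $I$ with probabilities in $\Pi$ and any $\Delta$ containing its supports,
- any two distinct faces $S,S'$ of the same size $k\geq1$, and
- any feasible assignment $z$ on $\Delta_k\setminus\{S,S'\}$.

Let $X$ and $Y$ be the sets of states feasible at $S$ and $S'$, given $z$. Then the matrix

$$M(x,y)=\Phi(z,x,y),\qquad x\in X,\ y\in Y,$$

has rank one.

**Remark 12.** Suppose that $r\le2$. Then $\Phi=1$ on assignments to $\Delta_k$ for $k\ge2$. On assignments to $\Delta_1$, formula (5) is a product with one factor for each face of size two. Only the factor of $S\cup S'$ depends on both $x$ and $y$. For finite $\Pi$, it therefore suffices to test the finitely many databases on two elements.

## 5 The Classification

Theorem 1 follows from Propositions 13, 14 and 15.

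### 5.1 Separable Queries

**Proposition 13.** *Let $\Pi$ be any set of rationals in $(0,1)$, finite or not. If $Q$ is hierarchical and $\Pi$-separable, then $\mathrm{PQE}_\Pi(Q)$ is solvable in polynomial time.*

*Proof.* On input $I$, let $\Delta$ consist of $\emptyset$ and all subsets of supports of $I$. It has $O(|I|)$ faces. Up to renaming, the states and the integers $c_\alpha(x)$ for faces of size at most $r$ form a fixed finite table. Hence all weights can be computed in polynomial time.

We recursively compute $\Phi(z)$ for feasible assignments $z$ on $\Delta_{k-1}$, where $\Delta_{-1}$ is the empty family. The case $k=0$ gives $Z(I)$.

Let $S_1,\dots,S_N$ be the faces of size $k$. If $N=0$, then $\Phi(z)=1$. Otherwise, let $X_i$ be the set of states feasible at $S_i$, which is non-empty by (F2). Consider

$$f(x_1,\dots,x_N)=\Phi(z,x_1,\dots,x_N)\qquad\text{on } X_1\times\dots\times X_N.$$

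This function is positive. By separability, the factor by which it changes when one argument changes is independent of each other argument. Fix any tuple $x^0$. Put $f_0=f(x^0)$, and let $f_i(x)$ be the value obtained by replacing the $i$-th entry of $x^0$ by $x$. Then

$$f(x_1,\dots,x_N)=f_0^{\,1-N}\prod_{i=1}^N f_i(x_i),$$

and therefore

$$\Phi(z)=f_0^{\,1-N}\prod_{i=1}^N\ \sum_{x\in X_i}w_{S_i}(x\mid z)\,f_i(x).$$

This requires $O(|I|)$ recursive calls on feasible assignments to $\Delta_k$, and the recursion has depth at most $r+1$. By Lemma 9, every returned value is the probability of an event in $I$, so it has polynomial bit length. ∎

### 5.2 Non-Hierarchical Queries

For $\Pi=\{1/2\}$, the next result can also be derived from [AK22] by the usual argument with cores [Gro07]. Theorem 6 gives a short direct proof.

**Proposition 14.** *If $Q$ is minimal and not hierarchical, then $\mathrm{PQE}_{\{\pi\}}(Q)$ is #P-hard for every rational $\pi\in(0,1)$.*

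*Proof.* Choose a disjunct $C$ and variables $a,b$ such that $C$ has $n_a\ge1$ facts containing $a$ but not $b$, has $n_b\ge1$ facts containing $b$ but not $a$, and has $n_{ab}\ge1$ facts containing both. Let $n_0$ be the number of remaining facts.

For a bipartite graph $G=(U,V,E)$, construct $I_G$ as follows. Copy each fact of the first kind for every $u\in U$, replacing $a$ by $u$. Copy each fact of the second kind for every $v\in V$, replacing $b$ by $v$. Copy each fact of the third kind for every edge $uv$, and keep the remaining facts once. Give all facts probability $\pi$. There is a natural homomorphism $h:I_G\to C$.

A subset $J$ of $I_G$ satisfies $Q$ exactly when it contains the entire copy of $C$ belonging to some edge. Indeed, suppose that $s:C'\to J$ is a homomorphism from a disjunct. By minimality, $C'=C$ and $h\circ s$ is an automorphism. After composing with its inverse, we may assume that $h\circ s$ is the identity. The image of $s$ is then such a copy.

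Put $\rho=\pi^{n_a}$, $\rho'=\pi^{n_b}$ and $\tau=\pi^{n_{ab}}$. We obtain $Z(I_G)=1-\pi^{n_0}+\pi^{n_0}Z'(G)$, where

$$Z'(G)=\sum_{A\subseteq U,\ B\subseteq V}\rho^{|A|}(1-\rho)^{|U\setminus A|}\,\rho'^{\,|B|}(1-\rho')^{|V\setminus B|}\,(1-\tau)^{e(A,B)}$$

and $e(A,B)$ counts the edges between $A$ and $B$. This is the state sum of a model on the power set of $\{a,b\}$, with two states at each vertex and one at each edge. By Theorem 6, we can evaluate $Z'$ on multigraphs as well.

Replace every edge of $G$ by $k_1$ parallel edges. Attach $k_2$ leaves to every vertex of $U$ and $k_3$ leaves to every vertex of $V$. After summing over the leaves, the last factor in $Z'$ becomes

$$(1-\tau)^{k_1e(A,B)}\,(1-\tau\rho')^{k_2|A|}\,(1-\tau\rho)^{k_3|B|}.$$

Lemma 4 yields the total weight of the pairs with $e(A,B)=0$ and prescribed sizes. All such pairs have the same known non-zero weight. Hence we can count the independent sets of $G$. ∎

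### 5.3 Non-Separable Queries

**Proposition 15.** *If $Q$ is hierarchical but not $\Pi$-separable, then $\mathrm{PQE}_\Pi(Q)$ is #P-hard.*

*Proof.* Fix $I,\Delta,k,S,S',z,X,Y$ as in Definition 11, such that the positive matrix $M$ has rank at least two. Put $K=\Delta_k\setminus\{S,S'\}$. Let $\mu(x)$ and $\nu(y)$ be the weights of $x\in X$ and $y\in Y$, given $z$. They are non-zero but may be negative. All these objects have constant size.

We first construct gadgets that distinguish states. We then locate an independent set problem inside $M$ and extract it by interpolation.

**Tests.** For every $T\in\Delta_k$ and all states $x\not\subseteq x'$ at $T$, fix a database $\gamma\in x\setminus x'$ whose elements outside $T$ are fresh. Give its facts a probability from $\Pi$, and call $\gamma$ a *test at $T$*. For any state $x''$ at $T$, define

$$g_\gamma(x'')=\Pr[\text{the random subset of }\gamma\text{ belongs to } x'']>0.$$

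Since $g_\gamma(x)=1>g_\gamma(x')$, the tests at $T$ distinguish any two states at $T$.

Add all tests to $I$, and all subsets of their supports to $\Delta$. Call the results $I^+$ and $\Delta^+$. Every new fact and every new face contains a fresh element, so the weights on $\Delta$ do not change. The symbol $\Phi$ will continue to refer to $I$ and $\Delta$. By Lemma 10 and Theorem 6, an oracle for $\mathrm{PQE}_\Pi(Q)$ lets us compute $Z(P)$ for *every* complex $P$ over $\Delta^+$.

To *attach* a test $\gamma$ to a cell $c$ of type $T$, add one cell for each new face of $\gamma$. Restrictions to subsets of $T$ are those of $c$, and all other restrictions are the corresponding new cells.

**Claim 16.** *Suppose that the states on $c$ and its restrictions are feasible, and that $c$ has state $x$. Summing over the states of the new cells gives the factor $g_\gamma(x)$.*

*Proof of the claim.* Let $x_B$ be the state of $c|_B$, and let $J$ be the random subset of $\gamma$. Apply Lemma 9 to $\gamma$, with the states fixed on the power set of $T$. The factor is the probability that $J_{B+e}\in x_B$ for all $B\subseteq T$ and $e\notin T$.

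By Lemma 7, the requirements for $B=T$ say that $J\in x$. They imply the other requirements, since $x\subseteq x_B$ by (F1) and states are closed under subsets. ◁

**Two polytope edges.** For $x\in X$, let $\mathbf a(x)$ be the integer vector listing the exponents in the prime factorisations of the following numbers: $g_\gamma(x)$ for all tests $\gamma$ at $S$, and $M(x,y)$ for all $y\in Y$. Define $\mathbf b(y)$ symmetrically. Because of the tests, both maps are injective.

Choose $x_0$ and $y_0$ such that $\mathbf a(x_0)$ and $\mathbf b(y_0)$ are vertices of the convex hulls of $\mathbf a(X)$ and $\mathbf b(Y)$. Since $M$ does not have rank one, the ratio

$$\frac{M(x,y)\,M(x_0,y_0)}{M(x,y_0)\,M(x_0,y)}$$

is not identically $1$. Choose a prime whose exponent $L(x,y)$ in this ratio is not identically zero. For fixed $y$, the number $L(x,y)$ is a linear function of $\mathbf a(x)-\mathbf a(x_0)$. For fixed $x$, it is a linear function of $\mathbf b(y)-\mathbf b(y_0)$.

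The cone of a polytope at a vertex is generated by the edges at that vertex. Starting from a pair with $L(x,y)\ne0$, we may therefore replace $x$ by some $x_1$ such that $\mathbf a(x_1)$ is adjacent to $\mathbf a(x_0)$, keeping $L$ non-zero. We may then replace $y$ by some $y_1$ in the same way.

Let $X'$ and $Y'$ be the sets of states whose vectors lie on these two edges. For $x\in X'$, write

$$\mathbf a(x)=\mathbf a(x_0)+\xi(x)\,\mathbf d,$$

where $\mathbf d$ is the primitive integer vector pointing along the edge. The numbers $\xi(x)$ are distinct non-negative integers, and $\xi(x_0)=0$. Define $\eta$ on $Y'$ in the same way. Linearity in each argument gives a constant $\kappa\ne0$ with

$$L(x,y)=\kappa\,\xi(x)\,\eta(y)\qquad(x\in X',\ y\in Y'). \tag{6}$$

**The reduction.** Let $G=(U,V,E)$ be a bipartite graph. Give a pair of maps $x:U\to X$ and $y:V\to Y$ the weight $\prod_{u}\mu(x_u)\prod_{v}\nu(y_v)$.

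**Claim 17.** *Using the oracle, we can compute in polynomial time the total weight of the pairs of maps with any prescribed values of*

$$\sum_{u\in U}\mathbf a(x_u),\qquad\sum_{v\in V}\mathbf b(y_v),\qquad\sum_{uv\in E}L(x_u,y_v). \tag{7}$$

*Proof of the claim.* Add a left vertex $\hat x$ for each $x\in X$ and a right vertex $\hat y$ for each $y\in Y$. For any bipartite multigraph $H$ on this enlarged vertex set, define a complex $P(H)$ with the following cells:

- one cell for each face in $K$;
- one cell of type $S$ for each left vertex, and one of type $S'$ for each right vertex;
- for each edge of $H$, a private cell for every face in $\Delta\setminus\Delta_k$.

A restriction to a face in $K$ is the unique cell of that type. For a private cell of an edge $uv$, a restriction to $S$ is $u$, a restriction to $S'$ is $v$, and a restriction to a face outside $\Delta_k$ is the private cell of that same edge.

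Let $\sigma$ be an assignment to the cells of the first two kinds, and let $W(\sigma)$ be the product of their weights. Let $m_\sigma(u,v)>0$ be the value of $\Phi$ at the assignment on $\Delta_k$ given by $\sigma$ on $K$, on $u$ and on $v$.

Summing over the private cells of an edge $uv$ gives exactly $m_\sigma(u,v)$. By Claim 16, attaching a test $\gamma$ to a cell $c$ gives the factor $g_\gamma(\sigma(c))$ whenever $W(\sigma)\ne0$.

Call the cells of $K$ and the added vertices *anchors*. There are constantly many. Consider the following functions of $\sigma$:

1. $g_\gamma(\sigma(c))$, for every anchor $c$ and every test at its type;
2. $\prod_{u\in U}g_\gamma(\sigma(u))$ for every test at $S$, and $\prod_{u\in U}m_\sigma(u,\hat y)$ for every $y\in Y$;
3. the two corresponding families of products over $V$;
4. $\prod_{uv\in E}m_\sigma(u,v)$, $\ \prod_{uv\in E}m_\sigma(u,\hat y_0)$ and $\prod_{uv\in E}m_\sigma(\hat x_0,v)$.

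By adding parallel edges to $H$ and attaching tests repeatedly, we realise any product of polynomially bounded powers of these functions. Lemma 4 therefore gives the total weight $W$ for each tuple of their values.

The first family determines the states of all anchors. Retain only those $\sigma$ that agree with $z$ on $K$ and give each $\hat x$ and $\hat y$ the state $x$ and $y$, respectively. The anchors then contribute a fixed non-zero factor, which we divide out.

The retained assignments of non-zero weight are exactly the pairs of maps in the claim, and for them $m_\sigma(u,v)=M(\sigma(u),\sigma(v))$. The remaining three families determine the three quantities in (7). ◁

An edge of a polytope is the set of maximisers of a linear functional. Thus the first sum in (7) tells us whether all $x_u$ lie in $X'$. If they do, it also determines $\sum_u\xi(x_u)$. The same applies to the second sum. Retain only the pairs of maps with values in $X'$ and $Y'$.

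By (6), the third sum now vanishes exactly when

$$A=\{u:x_u\ne x_0\}\qquad\text{and}\qquad B=\{v:y_v\ne y_0\}$$

have no edge between them. Retain only these pairs. Recording $\sum_u\xi(x_u)$ and $\sum_v\eta(y_v)$ as exponents of indeterminates $s$ and $t$, we obtain the polynomial

$$\sum_{e(A,B)=0}\mu(x_0)^{|U\setminus A|}\,\nu(y_0)^{|V\setminus B|}\,\varphi(s)^{|A|}\,\psi(t)^{|B|},$$

where

$$\varphi(s)=\sum_{x\in X'-x_0}\mu(x)\,s^{\xi(x)},\qquad\psi(t)=\sum_{y\in Y'-y_0}\nu(y)\,t^{\eta(y)}.$$

In each of these two sums the exponents are distinct and positive, and the coefficients are non-zero. So $\varphi$ and $\psi$ are non-constant, whatever the signs of the weights.

The products $\varphi(s)^i\psi(t)^j$ are therefore linearly independent. Solving a linear system gives the number of independent sets of $G$ with $i$ left and $j$ right vertices, for all $i$ and $j$. ∎

## 6 The Boundary of Tractability

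### 6.1 An Unsafe Query with Tractable Uniform Reliability

*Proof of Theorem 2.* Let $I$ be a database. For each ordered pair $(a,b)$ of its elements, including those with $a=b$, put

$$B_{ab}=\{h:\mathsf S_h(a,b)\in I\}.$$

For $B\subseteq\{0,\dots,4\}$ and $i,j\in\{0,1\}$, let $N_B(i,j)$ count the subsets of $B$ that

- contain neither $\{0,1,3\}$ nor $\{0,2,4\}$,
- do not contain $\{1,2\}$ if $i=1$, and
- do not contain $\{3,4\}$ if $j=1$.

Each disjunct of $Q_0$ uses binary facts on just one ordered pair. The number of subsets of $I$ that do not satisfy $Q_0$ is thus

$$\sum_{(i_a),(j_b)}\ \prod_{(a,b)}N_{B_{ab}}(i_a,j_b). \tag{8}$$

Here $i_a$ records whether $\mathsf R(a)$ is chosen, and is forced to be $0$ if $\mathsf R(a)\notin I$. Similarly, $j_b$ records whether $\mathsf T(b)$ is chosen.

Every matrix $N_B$ has rank one:

- If $1\notin B$ or $2\notin B$, it does not depend on $i$.
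- If $3\notin B$ or $4\notin B$, it does not depend on $j$.
- If $B=\{1,2,3,4\}$, then $N_B(i,j)=(4-i)(4-j)$.
- If $B=\{0,1,2,3,4\}$, then $N_B(i,j)=(5-i)(5-j)$, by Table 1.

Writing $N_B(i,j)=f_B(i)\,g_B(j)$, we can evaluate (8) in polynomial time as

$$\prod_a\Big(\sum_{i_a}\prod_b f_{B_{ab}}(i_a)\Big)\cdot\prod_b\Big(\sum_{j_b}\prod_a g_{B_{ab}}(j_b)\Big).$$

For hardness, note that $Q_0$ is hierarchical. Let $I$ consist of $\mathsf R(a)$, $\mathsf T(b)$ and the five facts $\mathsf S_h(a,b)$, where $a\ne b$. Give all facts probability $t$, and let $\Delta$ be the power set of $\{a,b\}$.

All disjuncts are rooted, so exactly one state is feasible at $\emptyset$. At $\{a\}$, every pattern has at most one variable, and no pattern is contained in $\{\mathsf R(a)\}$. Hence (3) consists of a single state for each of $\alpha=\emptyset$ and $\alpha=\{\mathsf R(a)\}$. These states are distinct, since only the first contains $\{\mathsf S_1(a,b),\mathsf S_2(a,b)\}$. Both are therefore feasible. The same holds at $\{b\}$.

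Let $\omega$ be the probability that neither of the two middle disjuncts holds. By Lemma 9,

$$M=\begin{pmatrix}\omega&\omega-\varepsilon\\ \omega-\varepsilon&\omega-2\varepsilon+\delta\end{pmatrix}.$$

Here $\varepsilon$ is the probability of that event together with the presence of $\mathsf S_1$ and $\mathsf S_2$, and $\delta$ is its probability together with the presence of $\mathsf S_1,\dots,\mathsf S_4$. Conditioning on $\mathsf S_0$ gives

$$\omega=1-t+t(1-t^2)^2,\qquad\varepsilon=t^2\big(1-t+t(1-t)^2\big),\qquad\delta=t^4(1-t).$$

Consequently,

$$\det M=\omega\delta-\varepsilon^2=t^5(1-t)^3(1+t)(2t-1).$$

This is non-zero for $t\in(0,1)\setminus\{1/2\}$, and Proposition 15 applies. ∎

### 6.2 Two Probabilities Suffice

The last proof uses an observation that also underlies [KS21]: a $2\times2$ determinant of multilinear polynomials has degree at most two in each variable, so three values per variable determine it.

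*Proof of Theorem 3.* We may assume that $Q$ is minimal. By Theorem 1, we may also assume that it is hierarchical and $\Pi$-separable, since otherwise $\mathrm{PQE}_\Pi(Q)$ is #P-hard. We show that $Q$ is then separable for the set of all rationals in $(0,1)$.

Take $I,\Delta,k,S,S',z,X,Y$ as in Definition 11, now with arbitrary probabilities. Let $x^*\in X$ and $y^*\in Y$ be the states supplied by (F2). It suffices to prove

$$\Phi(z,x,y)\,\Phi(z,x^*,y^*)=\Phi(z,x,y^*)\,\Phi(z,x^*,y) \tag{9}$$

for all $x\in X$ and $y\in Y$. Fix such a pair, and regard the probabilities of the facts of $I$ as variables. Probability $0$ means deleting a fact while keeping $\Delta$.

For each $T\in\Delta_k$, the weight of the state assigned to $T$ by $(z,x,y)$ is a non-zero multilinear polynomial in the probabilities of the facts with support $T$. It is therefore non-zero at some point with all coordinates in $\{0\}\cup\Pi$. Choose such a point for each $T$. Then $(z,x,y)$ remains feasible, and so do $x^*$ and $y^*$ by (F2).

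The four values in (9) are not affected by these choices. They are multilinear in the probabilities of the facts whose support has more than $k$ elements. By $\Pi$-separability, (9) holds whenever these probabilities all lie in the three-element set $\{0\}\cup\Pi$. The difference of its two sides has degree at most two in each variable, so it vanishes identically.

Proposition 13 now computes $Z(I)$ for all rational probabilities in $(0,1)$. Finally, facts of probability $0$ can be deleted. To allow facts of probability $1$, give them a common probability $t$ instead. Then $Z(I)$ is a polynomial in $t$ of degree at most $|I|$, and we interpolate it from values in $(0,1)$ and evaluate at $t=1$. ∎
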